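\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{open}[theorem]{Open Question}
\numberwithin{equation}{section}
\newenvironment{preview}[2]{\par\smallskip\noindent\textbf{#1} (#2)\textbf{.}\itshape}{\par\smallskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
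\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\minexp}{\widetilde{\alpha}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}

\title[The minimal exponent of the permanent]{The minimal exponent of the permanent, with applications to permanental ideals, de Rham cohomology, and exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by the problem of understanding the singularities and the de Rham cohomology of the permanent, we prove that the $n\times n$ permanent has minimal exponent exactly $n$. That is, once the trivial factor $s+1$ is removed, the largest root of its Bernstein--Sato polynomial is $-n$. This is the best value that any form of degree $n$ in $n^2$ variables can have; the determinant has minimal exponent $2$. We also show that the $t\times t$ subpermanents of a generic $m\times n$ matrix have log canonical threshold $mn/t$ whenever $t<\max(m,n)$, which is again the best possible value.

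It follows that the permanent hypersurface is $(n-1)$-Du Bois, and that all jet schemes of the maximal permanents of an $(n-1)\times n$ matrix are complete intersections. We determine the top piece of the Hodge filtration on the cohomology of the complement, and the exact decay exponent of exponential sums of the permanent to arbitrary moduli. The recent theorem of Xie, that the singular locus has codimension $2n$, follows in characteristic zero from the case of first-order jets. The proof uses no Gr\"obner degeneration. It combines Nadel vanishing with the Lefschetz formula for one permutation of the rows and columns.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The singularities of determinantal varieties are understood in great detail. Gaussian elimination gives their local structure, the straightening law gives their equations and Hilbert series, and the identity
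\begin{equation}\label{eq:cayley}
\det(\partial)\,\det(X)^{s+1}=(s+1)(s+2)\cdots(s+n)\,\det(X)^s ,
\end{equation}
traditionally named after Cayley (see \cite{CSS}), gives the Bernstein--Sato polynomial of the determinant. None of these tools is available for the permanent
\[
\per_n(X)=\sum_{\pi\in\mathfrak S_n}x_{1,\pi(1)}\cdots x_{n,\pi(n)}.
\]
Even the dimension of its singular locus was unknown until 2026. In this paper we determine a much finer invariant, its \emph{minimal exponent}, for every $n$. The answer is that the permanent has the same minimal exponent as the cone over a \emph{smooth} hypersurface of degree $n$ in $\PP^{n^2-1}$.

\subsection{Motivation}

Grochow and Natarajan \cite{GN} developed their theory of Gr\"obner bases for bideterminants with a view to computing de Rham cohomology in the Weyl algebra, by the method of Oaku and Takayama \cite{OT}. They close by proposing two directions \cite[\S\S9.3--9.4]{GN}. One is to understand permanental ideals and products of subpermanents (\emph{bipermanents}), with the singular locus of the permanent as the test case. The other is to understand the $D$-modules from which de Rham cohomology is computed.

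The minimal exponent $\minexp(f)$ of a polynomial $f$ links these two directions. It is defined from the Bernstein--Sato polynomial, whose integer roots are the starting point of the Oaku--Takayama algorithm. It says for how long the Hodge filtration on $\C[x,f^{-1}]$ is simply the filtration by order of pole. It also bounds the codimension of the singular locus from below by $2\minexp(f)$.

The codimension question, which goes back to von zur Gathen \cite{vzG}, was recently settled by Xie \cite{Xie}: the answer is $2n$. This shows that $\minexp(\per_n)\le n$, but it is the lower bound that has consequences. A dimension count sees only the set on which the partial derivatives vanish. A lower bound on $\minexp$ must control how closely they can come to vanishing, to every order and near every point.

\subsection{Overview of our work}

We prove the following:
\begin{itemize}
\item the permanent has minimal exponent $n$ (Theorem~\ref{thm:minexp}), so its hypersurface has $(n-1)$-Du Bois and $(n-2)$-rational singularities (Corollary~\ref{cor:dubois});
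\item every permanental ideal, other than the principal one generated by $\per_n$, has the largest log canonical threshold that its degree allows (Theorem~\ref{thm:lct}), and the same holds for the corresponding ideals of bipermanents (Corollary~\ref{cor:biperm});
\item the top piece of the Hodge filtration on the cohomology of the complement is a line, spanned by an explicit form (Theorem~\ref{thm:derham});
\item normalized complete exponential sums of $\per_n$ modulo $q$ have size $q^{-n+o(1)}$ as $q\to\infty$ through all integers (Theorem~\ref{thm:sums}), and the permanent of a real Gaussian matrix has a density with exactly $n-2$ continuous derivatives (Theorem~\ref{thm:gauss});
\item the jet schemes of the maximal permanents have the expected dimension in every order (Theorem~\ref{thm:jets}).
\end{itemize}

All of these come from one statement: the $n$ maximal permanents of an $(n-1)\times n$ matrix have log canonical threshold $n$. The idea of its proof is as follows. Regard the rows as points of $\PP^{n-1}$. If the threshold were smaller than $n$, the worst singularities would form a nonempty subscheme $Z\subseteq(\PP^{n-1})^{n-1}$ having the same coherent cohomology as a point. Every symmetry of finite order would then have a fixed point on $Z$. We use the symmetry that shifts the $n-1$ rows and the $n$ columns cyclically at the same time. Since $n-1$ and $n$ are coprime, its fixed points are matrices of rank one with no zero entries. The maximal permanents of such a matrix are nonzero, so no fixed point lies on $Z$.

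\subsection{Comparison to related work}

\textbf{Prior results on permanental varieties.}
Von zur Gathen \cite{vzG} gave a constant lower bound on the codimension of the singular locus. Boralevi, Carlini, Micha\l ek and Ventura \cite{BCMV} improved it to $6$ for $n\ge6$, and conjectured that the maximal permanents of a $k\times(k+1)$ matrix form a complete intersection. The closest work to ours is that of Xie \cite{Xie}. It proves this conjecture, shows that the complete intersection is reduced, and finds the dimensions of all permanental varieties, in every characteristic other than two. We recover the dimensions in characteristic zero (Corollary~\ref{cor:dim}), but obtain nothing about them in small characteristic. Xie's method is a degeneration, and this degeneration lowers the log canonical threshold (Remark~\ref{rmk:degeneration}), so it does not give our results.

The introduction of \cite{Xie} also reports Frobenius splitting results for prime sizes and for $3\times4$ matrices. A splitting of the complete intersection in one characteristic determines its threshold in characteristic zero, so results of that kind can give special cases of Theorem~\ref{thm:maximal}. We know of no earlier determination of the threshold or of the minimal exponent for general $n$.

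\textbf{Prior results on determinantal varieties.}
By \eqref{eq:cayley}, $\minexp(\det_n)=2$ for all $n\ge2$. The ideal of $t$-minors of an $m\times n$ matrix has threshold $\min_{0\le i<t}(m-i)(n-i)/(t-i)$; see \cite{Doc,MSV}. The term $i=0$ comes from the zero matrix. Our result says that for permanents no other point is worse than the zero matrix.

\textbf{Prior results on random permanents.}
Hunter, Kwan and Sauermann \cite{HKS} and Sun, Yang and Zeng \cite{SYZ} study permanents over finite fields, and the latter prove equidistribution in odd characteristic as $n\to\infty$. Koehler and Leung \cite{KL} bound the supremum of the density of a Gaussian permanent, with polynomial dependence on $n$. Our estimates concern a different regime. We fix $n$ and let the modulus or the frequency grow, and our constants depend on $n$.

\textbf{Related work on the method.}
Using the cohomology of an invariant multiplier ideal subscheme to constrain it is an idea of Nadel \cite{Nad}, and it is standard in the study of Fano varieties. The fixed point formula is that of Atiyah and Bott \cite{AB}, as extended to singular varieties in \cite{BFQ}. We therefore claim no novelty for Theorem~\ref{thm:fixed}. Testing a multilinear system on the diagonal goes back to Birch \cite{Bir}. The passage from thresholds to minimal exponents and to jet schemes is due to Musta\c t\u a \cite{Mus02,Mus22}. What is new is the application of the fixed point argument to multilinear maps with a twisted cyclic symmetry, and the results for the permanent that come out of it.

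\section{Preliminaries: permanental ideals, thresholds, and minimal exponents}

\begin{notation}
We work over $\C$ unless we say otherwise. For $1\le t\le m\le n$, let $I_t(m,n)$ be the ideal generated by the $t\times t$ subpermanents of a generic $m\times n$ matrix, and let $V_t(m,n)$ be the scheme that it defines. For an $(n-1)\times n$ matrix $A$, let $L(A)=(L_1(A),\dots,L_n(A))$, where $L_j(A)$ is the permanent of $A$ with column $j$ deleted. If $(A;u)$ denotes $A$ with an extra row $u$, then
\begin{equation}\label{eq:laplace}
\per_n(A;u)=\sum_{j=1}^n u_jL_j(A).
\end{equation}
\end{notation}

\begin{definition}[Log canonical threshold]
Let $I=\langle f_1,\dots,f_\ell\rangle$ be a nonzero proper ideal of $\C[x_1,\dots,x_M]$. Its \emph{log canonical threshold} $\lct(I)$ is the supremum of those $c>0$ for which $(\sum_i|f_i|^2)^{-c}$ is locally integrable on $\C^M$.
\end{definition}

We use the following standard properties \cite[Ch.~9]{Laz}. The threshold does not depend on the generators, is unchanged by adding unused variables, and satisfies $\lct(I)\le\lct(I')$ when $I\subseteq I'$. It is at most the codimension of $V(I)$. If the $f_i$ are forms of degree $d$, it is at most $M/d$. An ideal sheaf $\fa$ on a smooth variety has \emph{multiplier ideals} $\cJ(\fa^c)$. They are preserved by every automorphism that preserves $\fa$. The ideal $\cJ(\fa^c)$ is trivial near a point exactly when $(\sum_i|f_i|^2)^{-c}$ is integrable there, where the $f_i$ are local generators of $\fa$. In particular, its zero set lies in $V(\fa)$.

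\begin{fact}[{Nadel vanishing, \cite[Cor.~9.4.15]{Laz}}]\label{fact:nadel}
Let $X$ be a smooth projective variety, $\fa$ a nonzero ideal sheaf, and $c>0$ rational. Let $H$ and $B$ be divisors such that $\fa\otimes\cO_X(H)$ is globally generated and $B-cH$ is ample. Then $H^i(X,\cO_X(K_X+B)\otimes\cJ(\fa^c))=0$ for $i>0$.
\end{fact}

The \emph{jet scheme} $J_r(V)$ of $V=V(I)\subseteq\C^M$ parametrizes the solutions of $I$ in $(\C[z]/z^{r+1})^M$. It is a subscheme of $\C^{(r+1)M}$, and we measure its codimension there.

\begin{fact}[{\cite[Cor.~0.2]{Mus02}}]\label{fact:jets}
We have $\lct(I)=\inf_{r\ge0}\codim J_r(V)/(r+1)$.
\end{fact}

\begin{definition}[Minimal exponent]
Let $\cD$ be the Weyl algebra on $x_1,\dots,x_M$. The \emph{Bernstein--Sato polynomial} $b_f(s)$ of a nonconstant polynomial $f$ is the monic polynomial of least degree with $b_f(s)f^s\in\cD[s]\cdot f^{s+1}$. It is divisible by $s+1$, and its roots are negative rational numbers. The \emph{minimal exponent} $\minexp(f)$ is the negative of the largest root of $b_f(s)/(s+1)$, or $\infty$ if there is no root.
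\end{definition}

A form of degree $d\ge2$ in $M$ variables has $\minexp\le M/d$, with equality when it defines a smooth projective hypersurface \cite[Thm.~E]{MP20}.

\begin{fact}[{\cite[Cor.~1.2]{Mus22}}]\label{fact:mustata}
If $f_1,\dots,f_\ell$ are nonzero polynomials and $u_1,\dots,u_\ell$ are new variables, then $\minexp(\sum_ju_jf_j)=\lct(\langle f_1,\dots,f_\ell\rangle)$.
\end{fact}

\section{Main Results and Roadmap}

We collect the main statements here, under the numbers that they carry later. Section~\ref{sec:theory} proves a criterion that applies to any symmetric multilinear map.

\begin{preview}{Theorem~\ref{thm:multilinear}}{Twisted diagonal criterion}
Let $\Phi\colon V^k\to V'$ be a symmetric multilinear map that is equivariant for some $g\in\mathrm{GL}(V)$ of finite order. If $\Phi(v,gv,\dots,g^{k-1}v)\ne0$ for every eigenvector $v$ of $g^k$, then the ideal of $\Phi$ has threshold $\dim V$.
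\end{preview}

Section~\ref{sec:permanents} applies it to the maximal permanents. An inequality of H\"older type then handles every size.

\begin{preview}{Theorem~\ref{thm:lct}}{Thresholds of permanental ideals}
If $1\le t\le m\le n$ and $t<n$, then $\lct(I_t(m,n))=mn/t$.
\end{preview}

The case $t=m=n-1$ gives our main theorem.

\begin{preview}{Theorem~\ref{thm:minexp}}{Minimal exponent of the permanent}
For all $n\ge2$, we have $\minexp(\per_n)=n$.
\end{preview}

Section~\ref{sec:derham} derives the consequences for de Rham cohomology and the Weyl algebra, and Section~\ref{sec:sums} those for exponential sums and Gaussian matrices. Section~\ref{sec:dimension} treats jet schemes and dimensions. Two lemmas of a standard nature are proved in Appendix~\ref{sec:appendix}.

\section{Theory}\label{sec:theory}

\subsection{Invariant multiplier ideals have fixed points}

Let $\sigma$ be an automorphism of finite order of a projective variety $X$. For a $\langle\sigma\rangle$-equivariant coherent sheaf $\cF$, put
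\[
\Lambda(\cF)=\sum_i(-1)^i\tr\bigl(\sigma\mid H^i(X,\cF)\bigr).
\]
This number is additive on short exact sequences of equivariant sheaves.

\begin{lemma}[{cf.\ \cite{AB,BFQ}}]\label{lem:lefschetz}
If $\Supp\cF$ contains no fixed point of $\sigma$, then $\Lambda(\cF)=0$.
\end{lemma}

This is a special case of the Lefschetz formula for coherent sheaves. We give a short direct proof in Appendix~\ref{sec:appendix}.

\begin{theorem}[Fixed point principle]\label{thm:fixed}
Let $X$ be a smooth connected projective variety, $H$ an ample divisor, and $\fa$ a nonzero ideal sheaf such that $\fa\otimes\cO_X(H)$ is globally generated. Let $\sigma$ be an automorphism of finite order that preserves $\fa$ and has no fixed point in $V(\fa)$. Then $\cJ(\fa^c)=\cO_X$ for every rational $c>0$ such that $-K_X-cH$ is ample.
\end{theorem}

\begin{proof}
Suppose that $\cJ=\cJ(\fa^c)$ is not $\cO_X$. Then $H^0(X,\cJ)=0$, since the global functions on $X$ are constant. Fact~\ref{fact:nadel} with $B=-K_X$ gives $H^i(X,\cJ)=0$ for $i>0$. The sheaf $\cJ$ is preserved by $\sigma$, so $\Lambda(\cJ)$ is defined and equals $0$.

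The divisor $-K_X=(-K_X-cH)+cH$ is ample. By Kodaira vanishing $H^i(X,\cO_X)=0$ for $i>0$, so $\Lambda(\cO_X)=1$. Hence $\Lambda(\cO_X/\cJ)=1$. But the support of $\cO_X/\cJ$ lies in $V(\fa)$, which contains no fixed point. This contradicts Lemma~\ref{lem:lefschetz}.
\end{proof}

\subsection{Symmetric multilinear maps}

Let $V$ and $V'$ be nonzero finite-dimensional vector spaces. The \emph{ideal of} a multilinear map $\Phi\colon V^k\to V'$ is the ideal of $\C[V^k]$ generated by its components. We say that $\Phi$ is \emph{equivariant for} $g\in\mathrm{GL}(V)$ if there is a $g'\in\mathrm{GL}(V')$ with $\Phi(gv_1,\dots,gv_k)=g'\Phi(v_1,\dots,v_k)$ for all $v_1,\dots,v_k$.

\begin{theorem}[Twisted diagonal criterion]\label{thm:multilinear}
Let $\dim V=n\ge2$, and let $\Phi\colon V^k\to V'$ be a symmetric multilinear map that is equivariant for some $g\in\mathrm{GL}(V)$ of finite order. Suppose that
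\begin{equation}\label{eq:test}
\Phi(v,gv,\dots,g^{k-1}v)\ne0\qquad\text{for every eigenvector $v$ of $g^k$}.
\end{equation}
Then the ideal of $\Phi$ has log canonical threshold $n$.
\end{theorem}

\begin{proof}
The map $\Phi$ vanishes on the subspace $v_1=0$, so the threshold is at most $n$. Fix a rational number $c$ with $0<c<n$. We must show that $\|\Phi\|^{-2c}$ is locally integrable, where we have chosen Hermitian norms on $V$ and $V'$.

Let $X=\PP(V)^k$, and let $H$ be a divisor of multidegree $(1,\dots,1)$. The components of $\Phi$ are sections of $\cO_X(H)$, not all zero. They define an ideal sheaf $\fa$ such that $\fa\otimes\cO_X(H)$ is globally generated. The divisor $-K_X-cH\sim_\Q(n-c)H$ is ample. Define
\[
\sigma([v_1],\dots,[v_k])=([gv_k],[gv_1],\dots,[gv_{k-1}]).
\]
This is the product of two commuting automorphisms of finite order, so it has finite order. It preserves $\fa$, because $\Phi(gv_k,gv_1,\dots,gv_{k-1})=g'\Phi(v_1,\dots,v_k)$.

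At a fixed point of $\sigma$ we have $[v_{i+1}]=[gv_i]$ for $i<k$, and $[v_1]=[gv_k]=[g^kv_1]$. So the point is $([v],[gv],\dots,[g^{k-1}v])$ for an eigenvector $v$ of $g^k$. By \eqref{eq:test} it is not in $V(\fa)$. Theorem~\ref{thm:fixed} now gives $\cJ(\fa^c)=\cO_X$.

The function $\psi=\|\Phi(v_1,\dots,v_k)\|^2/\prod_i\|v_i\|^2$ is well defined on $X$. Locally it is comparable to the sum of the squared absolute values of generators of $\fa$. As $X$ is compact, $\psi^{-c}$ is integrable for the product of the Fubini--Study volumes. Polar coordinates in each copy of $V$ give, for every $R>0$,
\[
\int_{\|v_1\|,\dots,\|v_k\|\le R}\|\Phi\|^{-2c}
=\mathrm{const}\cdot\Bigl(\int_0^R\rho^{2n-1-2c}\,d\rho\Bigr)^{k}\int_X\psi^{-c}.
\]
The right-hand side is finite because $c<n$.
\end{proof}

\begin{example}[The untwisted case]
Let $f$ be a form of degree $k+1\ge2$ in $n\ge2$ variables that defines a smooth projective hypersurface, and let $\Phi$ be the polarization of its gradient. Then \eqref{eq:test} holds with $g=1$, so the ideal of $\Phi$ has threshold $n$. This refines the codimension bound that Birch \cite{Bir} obtained by intersecting with the diagonal. The permanent is, up to a scalar, the polarization of $x_1\cdots x_n$, which is singular in codimension two. That is why we need a nontrivial $g$.
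\end{example}

\section{Application to permanents and bipermanents}\label{sec:permanents}

\subsection{Thresholds of permanental ideals}

\begin{theorem}[Maximal permanents]\label{thm:maximal}
For $1\le k<n$, we have $\lct(I_k(k,n))=n$.
\end{theorem}

\begin{proof}
First let $k=n-1$. The map $L\colon(\C^n)^{n-1}\to\C^n$ is symmetric and multilinear in the rows, and its ideal is $I_{n-1}(n-1,n)$. Let $g$ be the cyclic shift of the coordinates of $\C^n$. Applying $g$ to every row permutes $L_1,\dots,L_n$, so $L$ is equivariant for $g$.

Since $g^{n-1}=g^{-1}$, an eigenvector $v$ of $g^{n-1}$ is an eigenvector of $g$. Thus $v$ is a nonzero multiple of $(1,\zeta,\dots,\zeta^{n-1})$ for some $\zeta$ with $\zeta^n=1$, and $L(v,gv,\dots,g^{n-2}v)$ is a nonzero multiple of $L(v,\dots,v)$. Finally,
\[
L_j(v,\dots,v)=(n-1)!\prod_{i\ne j}v_i\ne0 .
\]
So Theorem~\ref{thm:multilinear} applies, and the threshold is $n$.

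Now let $k<n-1$. Expanding $L_j$ along the first $k$ rows shows that $I_{n-1}(n-1,n)$ is contained in the ideal generated by the $k\times k$ subpermanents of those rows. Hence $\lct(I_k(k,n))\ge n$. The opposite inequality holds because a row can vanish in codimension $n$.
\end{proof}

\begin{remark}
The ideal of maximal \emph{minors} is also preserved by $\sigma$. For $n\ge3$, however, the minors vanish at the fixed points, since these have rank one. The factor $(n-1)!$ above is the only place where the proof tells the permanent from the determinant.
\end{remark}

\begin{theorem}[Thresholds of permanental ideals]\label{thm:lct}
If $1\le t\le m\le n$ and $t<n$, then $\lct(I_t(m,n))=mn/t$.
\end{theorem}

\begin{proof}
The ideal is generated by forms of degree $t$ in $mn$ variables, which gives the upper bound.

For the lower bound we use Finner's inequality \cite{Fin}, in the following form. Let $\mu$ be a probability measure, and let $\mathcal S$ be a family of subsets of $\{1,\dots,m\}$ in which each element occurs exactly $r$ times. If each $F_S\ge0$ is measurable and depends only on the coordinates in $S$, then
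\[
\int\prod_{S\in\mathcal S}F_S\,d\mu^m\le\prod_{S\in\mathcal S}\Bigl(\int F_S^{\,r}\,d\mu^m\Bigr)^{1/r}.
\]
Let $\mu$ be the uniform measure on a ball in $\C^n$ of any radius, so that $\mu^m$ is a measure on $m\times n$ matrices. Let $\mathcal S$ consist of all $b=\binom mt$ sets of $t$ rows; then $r=bt/m$. Let $\varphi_S$ be the sum of the squared absolute values of the $t\times t$ subpermanents in the rows $S$, and put $\varphi=\sum_S\varphi_S$. Then $\varphi\ge\prod_S\varphi_S^{1/b}$, so
\[
\int\varphi^{-c}\,d\mu^m\le\int\prod_S\varphi_S^{-c/b}\,d\mu^m\le\prod_S\Bigl(\int\varphi_S^{-ct/m}\,d\mu^m\Bigr)^{1/r}.
\]
By Theorem~\ref{thm:maximal}, the right-hand side is finite when $ct/m<n$.
\end{proof}

A \emph{bipermanent of shape} $\lambda=(\lambda_1,\dots,\lambda_p)$ is a product of $p$ subpermanents of sizes $\lambda_1,\dots,\lambda_p$. Its degree is $|\lambda|=\sum_i\lambda_i$.

\begin{corollary}[Bipermanents]\label{cor:biperm}
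Let $m\le n$, and suppose that $1\le\lambda_i\le\min(m,n-1)$ for all $i$. Then the bipermanents of shape $\lambda$ of a generic $m\times n$ matrix generate an ideal with threshold $mn/|\lambda|$.
\end{corollary}

\begin{proof}
The upper bound again comes from the degree. Let $\varphi_t$ be the function $\varphi$ of the preceding proof for size $t$. The sum of the squared absolute values of the generators is $\prod_i\varphi_{\lambda_i}$. By H\"older's inequality with exponents $|\lambda|/\lambda_i$, it suffices that each $\varphi_{\lambda_i}^{-c|\lambda|/\lambda_i}$ be locally integrable. By Theorem~\ref{thm:lct} this holds when $c<mn/|\lambda|$.
\end{proof}

\subsection{The Bernstein--Sato polynomial}

\begin{theorem}[Minimal exponent of the permanent]\label{thm:minexp}
For all $n\ge2$, we have $\minexp(\per_n)=n$. Equivalently, $-n$ is a root of $b_{\per_n}(s)/(s+1)$, and all other roots are smaller.
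\end{theorem}

\begin{proof}
By \eqref{eq:laplace} and Fact~\ref{fact:mustata}, $\minexp(\per_n)=\lct(I_{n-1}(n-1,n))$. This equals $n$ by Theorem~\ref{thm:maximal}.
\end{proof}

A reduced hypersurface $\{f=0\}$ is $k$-Du Bois if and only if $\minexp(f)\ge k+1$ \cite{JKSY,MOPW}. It is $k$-rational if and only if $\minexp(f)>k+1$ (see \cite{FL} and its appendix by Saito). The permanent is multilinear, hence squarefree, so we obtain:

\begin{corollary}\label{cor:dubois}
For $n\ge2$, the hypersurface $\{\per_n=0\}\subseteq\C^{n\times n}$ is $(n-1)$-Du Bois and $(n-2)$-rational. It is neither $n$-Du Bois nor $(n-1)$-rational.
\end{corollary}

\subsection{De Rham cohomology and the Weyl algebra}\label{sec:derham}

Fix $n\ge2$ and put $N=n^2$. Let $Y\subseteq\PP^{N-1}$ be the permanent hypersurface and $U$ its complement. Write $dx$ for the standard volume form on $\C^N$, and $\omega$ for its contraction with the Euler vector field. Then $\omega/\per_n^{\,n}$ is a regular form of top degree on $U$.

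We recall two facts about the Hodge filtration $F_\bullet$ on the sheaf $\cO(*Y)$ of functions with poles along $Y$; it has $F_r=0$ for $r<0$. First, $F_r=\cO((r+1)Y)$ whenever $0\le r\le\minexp-1$. This is due to Saito; see \cite[Cor.~C]{MP20}. It may be checked on the affine cone, because the filtration commutes with smooth pullback. Second, consider the subcomplex of the de Rham complex
\[
K_p=\bigl[\,\Omega^p\otimes F_0\to\Omega^{p+1}\otimes F_1\to\cdots\to\Omega^{N-1}\otimes F_{N-1-p}\,\bigr],
\]
placed in degrees $p,\dots,N-1$. The natural map $\mathbb H^i(\PP^{N-1},K_p)\to H^i(U,\C)$ is injective, and its image is the piece $F^pH^i(U,\C)$ of the Hodge filtration (\cite{Sai}; see also \cite{MP19}).

\begin{theorem}[Top piece of the Hodge filtration]\label{thm:derham}
The class of $\omega/\per_n^{\,n}$ in $H^{N-1}(U,\C)$ is nonzero, and it spans $F^{N-n}H^{N-1}(U,\C)$. Moreover, $F^{N-n}H^i(U,\C)=0$ for $i\ne N-1$, and $F^{N-n+1}H^i(U,\C)=0$ for all $i$.
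\end{theorem}

The vanishing statements also follow from the general comparison of the Hodge and pole order filtrations \cite{DD}. The nonvanishing is where Theorem~\ref{thm:minexp} is needed.

\begin{proof}
For $p\ge N-n$, the complex $K_p$ involves only $F_0,\dots,F_{n-1}$. By Theorem~\ref{thm:minexp}, its terms are therefore the sheaves $\Omega^{p+r}((r+1)n)$ for $0\le r\le N-1-p$. By Bott's formula, for $a>0$ the sheaf $\Omega^j(a)$ on projective space has no higher cohomology, and it has no sections if $a\le j$.

If $r\le n-2$, then $(r+1)(n-1)\le N-n-1$, which rearranges to $(r+1)n\le N-n+r$. So every term with $r\le n-2$ has no cohomology at all. For $p=N-n+1$ these are all the terms. For $p=N-n$ one term remains, namely $\Omega^{N-1}(N)\cong\cO$ in degree $N-1$. Its sections are the multiples of $\omega/\per_n^{\,n}$. The theorem now follows from the injectivity recalled above.
\end{proof}

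\begin{corollary}[Modules generated by negative powers]\label{cor:weyl}
Let $\cD$ be the Weyl algebra on the $N$ entries of the matrix. Inside $\C[x,\per_n^{-1}]$ we have
\[
\cD\cdot\per_n^{-1}=\cD\cdot\per_n^{-2}=\cdots=\cD\cdot\per_n^{-(n-1)}\subsetneq\cD\cdot\per_n^{-n}.
\]
\end{corollary}

\begin{proof}
Write $P=\per_n$. For $2\le j\le n-1$ we have $b_P(-j)\ne0$ by Theorem~\ref{thm:minexp}. Setting $s=-j$ in the functional equation gives $P^{-j}\in\cD\cdot P^{-j+1}$, which proves the equalities.

Suppose that $P^{-n}\in\cD\cdot P^{-1}$. Every element of $\cD$ has the form $h+\sum_i\partial_iQ_i$ with $h\in\C[x]$ and $Q_i\in\cD$. So $P^{-n}=hP^{-1}+\sum_i\partial_ig_i$ for some $g_i\in\C[x,P^{-1}]$. Take the parts of degree $-N$. The term $hP^{-1}$ drops out because $-n>-N$. Hence $dx/P^n=d\eta$ for a form $\eta$ that is regular on $\{P\ne0\}$ and invariant under scaling. Let $\iota$ be contraction with the Euler field. Cartan's formula gives $\omega/P^n=\iota\,d\eta=-d(\iota\eta)$. The form $\iota\eta$ is invariant under scaling and killed by $\iota$, so it descends to $U$. This contradicts Theorem~\ref{thm:derham}.
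\end{proof}

\subsection{Exponential sums and Gaussian matrices}\label{sec:sums}

A threshold over $\C$ controls volumes over the reals and the $p$-adic numbers. The following lemma is standard, and we prove it in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:volume}
Let $f_1,\dots,f_\ell\in\Z[x_1,\dots,x_M]$ generate a nonzero proper ideal with threshold $\lambda$ over $\C$.
\begin{enumerate}
\item There is a constant $C$ such that, for all primes $p$ and all $r\ge1$, the proportion of points of $(\Z/p^r)^M$ at which all $f_i$ vanish is at most $Cr^{M-1}p^{-\lambda r}$.
\item For $0<c<\lambda$, the function $(\sum_if_i^2)^{-c/2}$ is locally integrable on $\R^M$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Complete exponential sums]\label{thm:sums}
Let $n\ge2$ and $\varepsilon>0$. There is a constant $C_{n,\varepsilon}$ such that, for all $q\ge1$ and all $a$ coprime to $q$, the sum
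\[
S(a,q)=q^{-n^2}\sum_{X\in(\Z/q)^{n\times n}}e^{2\pi i\,a\per_n(X)/q}
\]
is real and satisfies $q^{-n}\le S(a,q)\le C_{n,\varepsilon}\,q^{-n+\varepsilon}$.
\end{theorem}

\begin{proof}
Sum over the last row using \eqref{eq:laplace}. This shows that $S(a,q)$ is the proportion $\rho(q)$ of $(n-1)\times n$ matrices $A$ over $\Z/q$ with $L(A)=0$. The matrices with first row zero give the lower bound.

The function $\rho$ is multiplicative by the Chinese Remainder Theorem. Put $M=n(n-1)$. By Theorem~\ref{thm:maximal} and Lemma~\ref{lem:volume}(1),
\[
\rho(q)\le q^{-n}\prod_{p^r\|q}Cr^{M-1}\le q^{-n}\tau(q)^{C'},
\]
where $\tau$ is the divisor function and $C'$ depends only on $n$. The bound $\tau(q)=q^{o(1)}$ completes the proof.
\end{proof}

For the determinant, the same sum is at least $p^{-2}$ at every prime $p$. Theorem~\ref{thm:sums} includes the moduli $q=2^r$, even though the permanent and the determinant agree modulo $2$.

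\begin{theorem}[Smoothness of the Gaussian permanent]\label{thm:gauss}
Let $n\ge2$, and let $G$ be an $n\times n$ matrix of independent standard real Gaussians. Then $\E\,e^{i\xi\per_n(G)}=|\xi|^{-n+o(1)}$ as $|\xi|\to\infty$. The random variable $\per_n(G)$ has a density that is of class $C^{n-2}$ on $\R$, but is not of class $C^{n-1}$ near $0$.
\end{theorem}

\begin{proof}
Let $A$ consist of the first $n-1$ rows of $G$. Integrating over the last row gives
\[
\phi(\xi):=\E\,e^{i\xi\per_n(G)}=\E\,e^{-\xi^2\|L(A)\|^2/2}>0 .
\]
Let $0<c<n$. By Theorem~\ref{thm:maximal} and Lemma~\ref{lem:volume}(2), $\|L\|^{-c}$ is locally integrable. It is homogeneous, so $\E\|L(A)\|^{-c}<\infty$. Since $e^{-y^2/2}=O(y^{-c})$ for $y>0$, we get $\phi(\xi)=O(|\xi|^{-c})$.

Now let $|\xi|\ge1$. With probability $\Omega(|\xi|^{-n})$, the first row of $A$ has norm at most $1/|\xi|$ and the other rows have norm at most $1$. On this event $\|L(A)\|=O(1/|\xi|)$. Hence $\phi(\xi)=\Omega(|\xi|^{-n})$, which proves the first claim.

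Taking $c>n-1$ shows that $|\xi|^{n-2}\phi(\xi)$ is integrable, so there is a density $w$ of class $C^{n-2}$. By Fourier inversion, the central difference of $w$ at $0$, of order $2n$ and step $h\in(0,1)$, has absolute value
\[
\frac1{2\pi}\int_\R\bigl(2\sin(h\xi/2)\bigr)^{2n}\phi(\xi)\,d\xi=\Omega(h^{n-1}).
\]
Here the lower bound comes from the range $1/h\le\xi\le2/h$. If $w$ were $C^{n-1}$ near $0$, Taylor's theorem would make this difference $o(h^{n-1})$.
\end{proof}

\section{Jet schemes and Krull dimension}\label{sec:dimension}

\begin{theorem}[Jets of maximal permanents]\label{thm:jets}
For $1\le k<n$ and all $r\ge0$, the scheme $J_r(V_k(k,n))$ has codimension $(r+1)n$. When $k=n-1$, it is a complete intersection.
\end{theorem}

\begin{proof}
The codimension is at least $(r+1)n$ by Theorem~\ref{thm:maximal} and Fact~\ref{fact:jets}. The jets with first row zero show that equality holds. When $k=n-1$, the scheme is defined by $(r+1)n$ equations.
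\end{proof}

We now show that Theorem~\ref{thm:jets} contains the dimension theorem of \cite{Xie} in characteristic zero. The singular locus is the case $m=n$, $t=n-1$, for which the proof uses only $r=1$.

\begin{corollary}[{Xie \cite[Thm.~1.1]{Xie}, in characteristic zero}]\label{cor:dim}
If $1\le t\le m\le n$ and $t<n$, then $\dim V_t(m,n)=n(t-1)$. In particular, the singular locus of $\{\per_n=0\}$ has codimension $2n$ in $\C^{n\times n}$.
\end{corollary}

\begin{proof}
Matrices supported on $t-1$ rows give the lower bound on the dimension. For the upper bound we use the following observation, which comes from Laplace expansion. If $A(z)$ is a matrix over $\C[z]$ and all $t\times t$ subpermanents of $A(0)$ vanish, then for $j\ge t$ every $j\times j$ subpermanent of $A(z)$ is divisible by $z^{j-t+1}$. Put $d=m-t+1$.

[Case 1: $m<n$]. Every jet of order $d-1$ whose constant term is in $V_t(m,n)$ lies in $J_{d-1}(V_m(m,n))$. By Theorem~\ref{thm:jets}, $\codim V_t(m,n)\ge dn$, as required.

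[Case 2: $m=n$]. Here $d\ge2$. Put $M=n(n-1)$. For $A\in V_t(n-1,n)$, the set
\[
T_A=\{u\in\C^n:(A;u)\in V_t(n,n)\}
\]
is a linear space. Let $Z_a$ be the locally closed set of those $A$ with $\dim T_A=a$. Then $\dim V_t(n,n)$ is the maximum of $\dim Z_a+a$ over the nonempty $Z_a$.

Fix $A\in Z_a$. The jets $A(z)$ of order $d-1$ with $A(0)=A$ form an affine space of dimension $(d-1)M$. By the observation, each satisfies $L(A(z))\equiv z^{d-1}w\pmod{z^d}$ for some $w\in\C^n$. For $u\in T_A$, the observation also gives $\per_n(A(z);u)\equiv0\pmod{z^d}$, so $\sum_ju_jw_j=0$ by \eqref{eq:laplace}. Thus $w$ lies in a fixed space of dimension $n-a$, and the condition $w=0$ amounts to $n-a$ equations. The constant jet satisfies them. Therefore
\[
\dim Z_a+(d-1)M-(n-a)\le\dim J_{d-1}(V_{n-1}(n-1,n))=dM-dn .
\]
This rearranges to $\dim Z_a+a\le n^2-dn=n(t-1)$.
\end{proof}

\begin{remark}[Why degeneration does not suffice]\label{rmk:degeneration}
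On a chart where one entry equals $1$, the argument in \cite{Xie} degenerates $I_k(k,k+1)$ to an ideal with the following generators: the maximal permanents of a $(k-1)\times k$ matrix $B$, and one further polynomial that is homogeneous of degree $k-2$ in the entries of $B$. Let $k\ge3$, and consider jets of order $k-2$ with $B(0)=0$. They kill the permanents, and one more condition kills the last generator. By Fact~\ref{fact:jets}, the threshold of the degenerate ideal is at most $(k(k-1)+1)/(k-1)$. This is less than $k+1$. So the degeneration preserves the dimension but not the threshold.
\end{remark}

\section{Future directions and open questions}

\subsection{The rest of the Bernstein--Sato polynomial}
Theorem~\ref{thm:minexp} locates one root, and Theorem~\ref{thm:derham} one cohomology class. The multiplicity of that root should govern the logarithmic factors hidden in Theorems~\ref{thm:sums} and~\ref{thm:gauss}.

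\begin{open}
What is the multiplicity of $-n$ as a root of $b_{\per_n}(s)$? What is the smallest integer root?
\end{open}

\subsection{Positive characteristic}
Our proof uses a vanishing theorem, and it uses $(n-1)!\ne0$. Xie's dimension theorem needs only that the characteristic is not two.

\begin{open}
Does Theorem~\ref{thm:jets} hold in every odd characteristic?
\end{open}

\subsection{Extensions to other polynomials}
Theorem~\ref{thm:multilinear} needs a symmetry whose fixed points all avoid the zero locus. We have not found one for the hafnian, or for immanants other than the permanent.

\begin{open}
For $n\ge2$, does the hafnian of a $2n\times2n$ symmetric matrix have minimal exponent $2n-1$, the largest value allowed by its degree and number of variables?
\end{open}

\appendix
\section{Deferred proofs from Sections \ref{sec:theory} and \ref{sec:permanents}}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:lefschetz}]
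Let $\Gamma=\langle\sigma\rangle$. We use induction on $\dim\Supp\cF$, the case $\cF=0$ being trivial.

We first reduce to the case where $\Gamma$ permutes the associated subvarieties of $\cF$ transitively. Take an associated subvariety of least dimension, and let $\cF'$ be the subsheaf of sections supported on the union of its $\Gamma$-translates. Then $\cF'$ is equivariant. Its associated subvarieties are those translates, and the associated subvarieties of $\cF/\cF'$ are the remaining ones. The reduction follows from the additivity of $\Lambda$, by induction on the number of orbits.

Choose a closed point on one associated subvariety, and let $O$ be its $\Gamma$-orbit. Then $O$ meets every associated subvariety, and $d=|O|\ge2$ by hypothesis. Let $\mathcal A$ be a $\Gamma$-linearized ample line bundle, for example the tensor product of the translates of any ample line bundle. Replace $\mathcal A$ by a large power whose exponent is divisible by $|\Gamma|$. Then the stabilizers of the points of $O$ act trivially on the fibers of $\mathcal A$, and the restriction $H^0(X,\mathcal A)\to H^0(O,\mathcal A|_O)$ is surjective.

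The target of this restriction is the permutation representation of $\Gamma$ on $O$. For each $\zeta$ with $\zeta^d=1$, it contains an eigenvector of $\sigma$ with eigenvalue $\zeta$ that vanishes at no point of $O$. Since $\sigma$ acts semisimply, this lifts to an eigenvector $s_\zeta\in H^0(X,\mathcal A)$. The section $s_\zeta$ does not vanish identically on any associated subvariety, so it is a nonzerodivisor on $\cF$. We get an equivariant exact sequence
\[
0\to\cF\otimes\C s_\zeta\to\cF\otimes\mathcal A\to\mathcal Q_\zeta\to0 .
\]
The support of $\mathcal Q_\zeta$ lies in $\Supp\cF$ and has smaller dimension, so $\Lambda(\mathcal Q_\zeta)=0$ by induction. Therefore $\Lambda(\cF\otimes\mathcal A)=\zeta\,\Lambda(\cF)$ for every $d$-th root of unity $\zeta$. As $d\ge2$, this forces $\Lambda(\cF)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
Choose a log resolution $h\colon Y\to\mathbb A^M_\Q$ of the ideal that is defined over $\Q$ and is an isomorphism away from its zero locus. Write the pullback of the ideal as $\cO_Y(-\sum_iN_iE_i)$, with all $N_i\ge1$, and write the relative canonical divisor as $\sum_i(\nu_i-1)E_i$. Then $\lambda=\min_i\nu_i/N_i$ \cite[\S9.3]{Laz}, so $\nu_i\ge\lambda N_i$ for all $i$.

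Let $K$ be $\R$ or $\Q_p$. Near a $K$-point of $Y$ that lies on exactly $j$ of the divisors, say $E_1,\dots,E_j$, there are analytic coordinates $z_1,\dots,z_M$ in which
\begin{equation}\label{eq:monomial}
\max_a|f_a\circ h|=\alpha\prod_{i\le j}|z_i|^{N_i},\qquad|\mathrm{Jac}\,h|=\beta\prod_{i\le j}|z_i|^{\nu_i-1},
\end{equation}
with $\alpha$ and $\beta$ continuous and positive. Part (2) follows by changing variables, since $h$ is proper and $\nu_i-1-cN_i>-1$.

For part (1), we must bound the Haar measure of $\{x\in\Z_p^M:\max_a|f_a(x)|\le p^{-r}\}$. For $1\le j\le M$, the integral of $\prod_{i\le j}|z_i|^{\nu_i-1}$ over the part of $(p\Z_p)^j$ where $\prod_{i\le j}|z_i|^{N_i}\le p^{-r}$ is at most
\begin{equation}\label{eq:sum}
\sum_{\substack{e_1,\dots,e_j\ge1\\ \sum N_ie_i\ge r}}p^{-\sum\nu_ie_i}\le\sum_{s\ge r}s^{M-1}p^{-\lambda s}\le r^{M-1}p^{-\lambda r}\sum_{u\ge0}(1+u)^{M-1}2^{-\lambda u}.
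\end{equation}
The last sum is finite and does not depend on $p$ or $r$.

For all but finitely many $p$, the resolution has good reduction (\cite{Den}; see \cite{VZ} for ideals). This has the following consequence. The set $h^{-1}(\Z_p^M)$ is a disjoint union of residue discs isomorphic to $(p\Z_p)^M$, one for each point of $Y(\mathbb F_p)$. On each disc, \eqref{eq:monomial} holds with $\alpha=\beta=1$, where $j$ counts the divisors through the corresponding $\mathbb F_p$-point. Discs with $j=0$ contribute nothing. For each $j\ge1$ there are $O(p^{M-j})$ discs, with a constant independent of $p$, and each contributes at most $p^{-(M-j)}$ times \eqref{eq:sum}. This proves the bound for these primes.

For each of the finitely many remaining primes, cover the compact set $h^{-1}(\Z_p^M)$ by finitely many charts isomorphic to $(p\Z_p)^M$, on each of which $\alpha$ and $\beta$ are constant. Charts with $j=0$ contribute only for bounded $r$. For the others, \eqref{eq:sum} applies with $r$ shifted by a bounded amount. Enlarging $C$ completes the proof.
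\end{proof}

\end{document}
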